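\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{assmp}{Assumption}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\B}{\boldsymbol}
\newcommand{\M}{\mathbf}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{Dense Estimators Cannot Replace Discrete Optimization:\\ A Near-Linear Sample Barrier for Sparse and Grouped Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Estimators based on $\ell_0$ constraints predict well from about $k\log p$ observations under no conditions on the design, but they are expensive to compute. Existing worst-case hardness results apply to estimators with sparse output, and so leave room for a fast, dense substitute. We show that no such substitute exists for out-of-sample prediction with an arbitrary random design. Our only assumption is that cliques of every fixed size cannot be detected within a common polynomial time bound. For every $\varepsilon>0$ and every polynomial time budget, there is a \emph{constant} sparsity level at which no estimator of the coefficient vector can guarantee even an inverse-polynomial out-of-sample $R^2$ from $p^{1-\varepsilon}$ observations. This holds with bounded covariates and no noise. The exponent is optimal, since least squares succeeds with about $p$ observations. The result extends to additive models of polynomially bounded roughness, and to arbitrary functions of $r$ learned linear forms whenever $nr\le p^{1-\varepsilon}$. It does not cover unrestricted nonlinear predictors.
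\end{abstract}

\section{Introduction}

Consider a linear regression with response vector $\M y$, an $n\times p$ model matrix $\M X$, and a partition of the $p$ predictors into $q$ groups. Write $G(\B\beta)$ for the number of groups on which $\B\beta$ is nonzero. Hazimeh, Mazumder and Radchenko~\cite{HMR} study the Group~$\ell_0$ estimator
\begin{equation}\label{eq:l0}
\min_{\B\beta}~\|\M y-\M X\B\beta\|_2^2\quad\text{s.t.}\quad G(\B\beta)\le k,
\end{equation}
which is best subset selection when all groups have size one. Its main theoretical advantage over Group Lasso~\cite{YL} is a prediction error bound that needs no eigenvalue condition. Its price is a discrete optimization problem.

It is natural to ask whether this price must be paid. A statistician who wants accurate predictions does not have to solve~\eqref{eq:l0}, or even to return a sparse vector. Some other tractable method might deliver a dense coefficient vector that predicts as well on every design. We show that, for random designs, such methods cannot improve on the sample size of ordinary least squares by any fixed power of~$p$, uniformly over constant sparsity levels.

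\smallskip
\noindent\textbf{Computation.} Problem~\eqref{eq:l0} is NP-hard~\cite{Nat}, and remains hard when both the sparsity and the residual are relaxed~\cite{FKT}. Zhang, Wainwright and Jordan~\cite{ZWJ14} turned worst-case hardness into a lower bound on the prediction error of estimators with sparse output, and pointed out that their argument says nothing about dense estimators. They later treated local optima of coordinate-separable M-estimators~\cite{ZWJ17}. The lattice-based reductions in~\cite{GVV} also concern sparse output.

\smallskip
\noindent\textbf{Statistical properties.} For estimators with unrestricted output, \cite{BDT,KKMR} give evidence, through average-case conjectures on sparse principal component analysis, that roughly $k^2$ observations are needed. Chandrasekaran, Meka and Stavropoulos~\cite{CMS} show that random supports are tractable for every design. They highlight the question of whether efficient methods need a number of observations close to~$p$ in the worst case. Our theorem answers a version of that question: the covariate distribution is arbitrary, as in distribution-free regression~\cite{MVZ}, and the fitted model is linear or belongs to the larger families of Section~\ref{sec:families}. Trade-offs between time and sample size are known for specially constructed concept classes, under cryptographic assumptions~\cite{Ser} and under NP-hardness assumptions~\cite{BKST}.

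\smallskip
\noindent\textbf{Contributions.} Our results can be summarized as follows.
\begin{itemize}
\item We prove a lower bound of $p^{1-\varepsilon}$ observations for polynomial-time estimators with dense output (Theorem~\ref{thm:main}). It rests on a worst-case assumption and holds at constant sparsity, where Problem~\eqref{eq:l0} needs $O(\log p)$ observations. Below the barrier the failure is complete: the out-of-sample $R^2$ is smaller than any prescribed inverse power of $p$.
\item The bound survives oracle tuning and an arbitrary link function. It covers smooth additive models, and gives the trade-off $nr>p^{1-\varepsilon}$ for methods that use $r$ learned linear forms (Corollary~\ref{cor:methods}).
\item The exponent cannot be improved. Problem~\eqref{eq:l0} with about $p^{1/k}$ arbitrarily chosen groups is tractable and needs $O(kp^{1-1/k}\log p)$ observations (Proposition~\ref{prop:upper} and Remark~\ref{rem:sharp}).
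\end{itemize}
We do not obtain this barrier for all nonlinear predictors, for Gaussian designs, or for the in-sample error analyzed in~\cite{HMR}. Section~\ref{sec:conclusion} discusses these limits.

\smallskip
\noindent\textbf{Organization.} Section~\ref{sec:problems} describes the models and estimators. Section~\ref{sec:hard} constructs the hard designs, and Section~\ref{sec:theory} states the statistical results. All proofs are in the appendix.

\smallskip
\noindent\textbf{Notation.} We write $[m]=\{1,\dots,m\}$, $\Supp(\M z)$ for the set of nonzero coordinates of $\M z$, and $\|\M z\|_0$ for its size. The vector $\M z_J$ agrees with $\M z$ on $J$ and is zero elsewhere. The $j$th standard basis vector is $\M e_j$, and $\clip(t)=\max\{-1,\min\{1,t\}\}$.

\section{Estimation problems considered}\label{sec:problems}

\subsection{Linear model with an arbitrary random design}

We observe $n$ independent copies of $(\M x,y)\sim P$. Let $\mathcal P(p,k)$ be the set of distributions under which $\M x\in[-1,1]^p$, the response $y$ is uniform on $\{-1,1\}$, and
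\[
y=\M x^\top\B\beta^*\quad\text{almost surely, for some }\B\beta^*\text{ with }\|\B\beta^*\|_0\le k .
\]
A lower bound for this small class applies to every model that contains it. It also persists when independent Gaussian noise is added to the training responses, because an estimator could add that noise itself. We measure the quality of a predictor $f$ on a new observation by
\[
R^2_P(f)=1-\EE_P\big(y-f(\M x)\big)^2 .
\]
The zero predictor has $R_P^2=0$, and the true regression function has $R^2_P=1$. Replacing $f$ by $\clip(f)$ never decreases $R^2_P$.

\subsection{Families of predictors}\label{sec:families}

We require an estimator only to propose linear forms. The rest of the fitted model is then chosen by an oracle that knows $P$.

\begin{definition}\label{def:family}
Let $c$ be a positive integer, and let $\mathcal B=(\M B_1,\dots,\M B_N)$ be a list of $N\le p^c$ matrices in $\RR^{r\times p}$. The family $\mathcal F_c(\mathcal B)$ consists of the functions
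\[
f(\M x)=\sum_{i=1}^N\Phi_i(\M B_i\M x,\M x),
\]
where each $\Phi_i:\RR^r\times\RR^p\to[-p^c,p^c]$ is Borel measurable and satisfies
\[
|\Phi_i(\M t,\M x)-\Phi_i(\M t,\M x')|\le p^c\|\M x-\M x'\|_\infty\quad\text{for all }\M t,\M x,\M x'.
\]
We set $R^2_{P,c}(\mathcal B)=\sup_{f\in\mathcal F_c(\mathcal B)}R^2_P(f)$.
\end{definition}

The matrices may be dense and their entries may be arbitrarily large. No regularity is imposed on $\Phi_i$ in its first argument. For example, a coefficient vector $\widehat{\B\beta}$ corresponds to $N=r=1$ and $\M B_1=\widehat{\B\beta}^\top$, and the family then contains $\clip(\M x^\top\widehat{\B\beta})$.

\subsection{Computational model}

A \emph{procedure} is a randomized algorithm that, given $p$, computes positive integers $n=n(p)$ and $r=r(p)$, receives $n$ observations, and returns a list $\widehat{\mathcal B}$ of rational $r\times p$ matrices. It may read any entry of the data to accuracy $2^{-b}$ at cost $b$. As usual, its guarantees must hold whichever valid approximations are supplied. We use the following assumption.

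\begin{assmp}\label{as:clique}
There is no constant $C$ such that, for every fixed $h$, some randomized algorithm decides whether a graph on $L$ vertices has a clique of size $h$ in time $O(L^C)$, with error probability at most $1/3$.
\end{assmp}

This is a standard randomized form of the conjecture $\mathrm{FPT}\ne\mathrm{W}[1]$. It follows from the randomized exponential time hypothesis; see~\cite{CHKX}. It concerns worst-case graphs and involves no distribution on instances.

\section{Hard Designs}\label{sec:hard}

The construction has two parts. We first encode a graph in a linear system whose solutions are either very sparse or nearly dense. We then turn the system into a regression problem in which dense solutions are useless for prediction.

\subsection{A linear system with a near-linear sparsity gap}

\begin{prop}\label{prop:gap}
Fix integers $h\ge2$ and $\ell\ge1$. There are integers $k$, $D$, $u_0$, depending only on $(h,\ell)$, and a randomized algorithm with the following properties. Its input is a graph on $L$ vertices and a power of two $u\ge\max\{u_0,L^{1/h}\}$. Put
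\[
p=u^{5h(\ell+4)}\qquad\text{and}\qquad s=p^{\ell/(\ell+4)}.
\]
In time $O(p^{C_0})$, where $C_0$ is a universal constant, the algorithm returns a rational matrix $\M M\in[-1,1]^{p\times p}$ and a rational vector $\M a\in[0,1]^p$ such that:
\begin{enumerate}
\item If the graph has a clique of size $h$, then there is a vector $\M z^*$ with $\M M\M z^*=\M 0$, $\M a^\top\M z^*=1$ and $\|\M z^*\|_0\le\|\M z^*\|_1\le k$.
\item If it has none, then with probability at least $0.99$,
\begin{equation}\label{eq:gap}
|\M a^\top\M z|\le p^D\|\M M\M z\|_1\quad\text{for all }\M z\text{ with }\|\M z\|_0\le s .
\end{equation}
\end{enumerate}
\end{prop}

Constant-factor gaps for the analogous parameterized problem over finite fields are established in~\cite{BBE,GLZ}. We need a much larger gap, over the reals and in the stable form~\eqref{eq:gap}, so we give a complete proof. It represents each vertex by a short sparse vector, and a clique by the tensor product of the vectors of its vertices. This gives a gap of order $L^{1/h}$. Chaining copies of the resulting system through an expander multiplies the gaps while only adding the dimensions.

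We use~\eqref{eq:gap} through its dual form.

\begin{definition}
A set $J\subseteq[p]$ is \emph{masked} if there is a vector $\B\lambda$ with $\|\B\lambda\|_\infty\le p^D$ and $(\M a-\M M^\top\B\lambda)_J=\M 0$.
\end{definition}

Whether $J$ is masked can be decided by linear programming. Under~\eqref{eq:gap}, every set $J$ of size at most $s$ is masked. Indeed, as $\M z$ ranges over the vectors supported on $J$, the map $\M M\M z\mapsto\M a^\top\M z$ is a well-defined linear functional of norm at most $p^D$ with respect to $\|\cdot\|_1$. The Hahn--Banach theorem then supplies $\B\lambda$.

\subsection{Rare perturbations of the covariates}\label{sec:design}

Fix $\delta,\eta\in(0,1)$. Draw the following independently: a uniform sign $y$; vectors $\B\omega$ and $\B\xi$, uniform on $[-1,1]^p$; and a set $\cE\subseteq[p]$ that contains each index independently with probability~$\eta$. Define
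\begin{equation}\label{eq:design}
\M x=\frac{\delta y\,\M a+\M M^\top\B\omega+\B\xi_{\cE}}{p+2}\in[-1,1]^p,
\end{equation}
and let $P_0$ be the law of $(\M x,y)$. We can sample from $P_0$ without knowing whether the graph has a clique.

Suppose that it has one, and let $S=\Supp(\M z^*)$. Let $P_*$ be the law of $(\M x,y)$ conditional on $\cE\cap S=\emptyset$. Under $P_*$ we have $y=\M x^\top\B\beta^*$ with $\B\beta^*=(p+2)\M z^*/\delta$, so that $P_*\in\mathcal P(p,k)$. If $\eta\le1/(2nk)$, then a sample of size $n$ from $P_0$ is, with probability at least $1/2$, a sample from $P_*$.

The perturbations are therefore too rare to single out the relevant covariates. On the other hand, each new observation contains about $\eta p$ of them, and a dense predictor will meet some. Using sparse noise to separate sparse linear forms from dense ones is an idea familiar from H{\aa}stad's tests~\cite{Has} and Alekhnovich's cryptosystem~\cite{Ale}. The next two lemmas make it quantitative for real matrices with entries of arbitrary size.

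Given $\M B\in\RR^{r\times p}$ and $I\subseteq[p]$, define
\begin{equation}\label{eq:J}
J_{\M B}(I)=\big\{j\in[p]:\ \M B\M e_j\ne\M B\B\zeta\ \text{ for all }\B\zeta\in[-1,1]^p\text{ with }\Supp(\B\zeta)\subseteq I\big\}.
\end{equation}
These are the covariates whose effect on $\M B\M x$ cannot be imitated by bounded perturbations on $I$.

\begin{lem}\label{lem:support}
For every $\M B\in\RR^{r\times p}$, we have $\PP\big(|J_{\M B}(\cE)|>s\big)\le(p+1)^re^{-\eta s}$.
\end{lem}

\begin{lem}\label{lem:shift}
Let $\Phi:\RR^r\times\RR^p\to[-1,1]$ be Borel measurable and $1$-Lipschitz in its second argument with respect to $\|\cdot\|_\infty$. If $J_{\M B}(I)$ is masked, then
\[
\big|\EE\big[y\,\Phi(\M B\M x,\M x)\mid\cE=I\big]\big|\le7\delta p^{D+3}.
\]
\end{lem}

Together, the lemmas show that any useful matrix $\M B$, however dense, leads to a small set that is not masked. Such a set is evidence of a clique.

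\section{Statistical Theory}\label{sec:theory}

\subsection{The Group $\ell_0$ estimator}

We first record a benchmark. It is a noiseless, out-of-sample counterpart of Theorem~3 in~\cite{HMR}, and it follows from the sample compression argument of Littlestone and Warmuth~\cite{LW}.

\begin{prop}\label{prop:upper}
Suppose that each of the $q$ groups has at most $T$ predictors, and that $y=\M x^\top\B\beta^*\in[-1,1]$ almost surely, where $G(\B\beta^*)\le k\le q$. Let $\widehat{\B\beta}$ be a global solution of~\eqref{eq:l0} of smallest Euclidean norm. If $n\ge2kT$, then with probability at least $1-\alpha$,
\[
\EE_P\big(y-\clip(\M x^\top\widehat{\B\beta})\big)^2\le\frac{8\,[\,kT\log(n+1)+k\log q+\log(1/\alpha)\,]}{n}.
\]
\end{prop}

With groups of size one, $O(k\log p)$ observations therefore give an expected $R^2$ of at least $0.99$, uniformly over $\mathcal P(p,k)$.

\subsection{Polynomial-time estimators}

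We now state the main result.

\begin{thm}\label{thm:main}
Suppose that Assumption~\ref{as:clique} holds. For every $\varepsilon\in(0,1)$ and every positive integer~$c$, there is an integer $k$ with the following property. Consider any procedure that runs in time $O(p^c)$, returns at most $p^c$ matrices, and satisfies
\[
n(p)\,r(p)\le p^{1-\varepsilon}
\]
for all large $p$. Then, for infinitely many $p$,
\[
\inf_{P\in\mathcal P(p,k)}\EE\,R^2_{P,c}(\widehat{\mathcal B})<p^{-c}.
\]
\end{thm}

The expectation is over the sample and the internal randomness of the procedure. The procedure may depend on $k$. To prove the theorem, we show that a procedure violating it would make the following algorithm a fast test for cliques.

\begin{itemize}
\item[]\emph{\underline{Algorithm 1: Clique Detection from a Regression Procedure}}
\item\textbf{Input:} The pair $(\M M,\M a)$ that Proposition~\ref{prop:gap} builds from a graph. Set $\delta=p^{-(D+3c+6)}$, and let $\eta$ be the power of $1/2$ in the interval $(1/(4nk),1/(2nk)]$.
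\item\textbf{Repeat} Steps 1--3 independently $64p^{3c}$ times:
\begin{enumerate}
\item Run the procedure on $n$ observations from $P_0$, obtaining a list $\widehat{\mathcal B}$.
\item Draw a new set $\cE$, and compute $J_{\M B}(\cE)$ by linear programming for each $\M B\in\widehat{\mathcal B}$.
\item If one of these sets has size at most $s$ and is not masked, report a clique and stop.
\end{enumerate}
\item\textbf{Otherwise,} report that there is no clique.
\end{itemize}

The next result spells out the consequences for familiar methods.

\begin{cor}\label{cor:methods}
Suppose that Assumption~\ref{as:clique} holds. For every $\varepsilon\in(0,1)$ and every positive integer~$c$, there is an integer $k$ such that no method of the following kinds, running in time $O(p^c)$, has expected $R^2_P$ at least $p^{-c}$ for all large $p$ and all $P\in\mathcal P(p,k)$.
\begin{enumerate}
\item Methods that use $n\le p^{1-\varepsilon}$ observations and return a coefficient vector, or a path of coefficient vectors. An oracle may choose the best vector and the best link function.
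\item Methods that use $n\le p^{1-\varepsilon}$ observations and return an additive cubic spline $\sum_jf_j(x_j)$, possibly clipped, with $\sum_j\|f_j''\|_{L_2[-1,1]}\le p^c$.
\item Methods with $nr\le p^{1-\varepsilon}$ that return $r$ linear forms, followed by any function of those forms. Examples are screening down to $r$ covariates, multi-index models, and layered neural networks of any depth whose first layer has $r$ units.
\item Methods with $nr\le p^{1-\varepsilon}$ that return an average of regression trees of depth at most $r$, with arbitrary linear splits and leaf values in $[-1,1]$.
\end{enumerate}
\end{cor}

\begin{remark}
Part~1 includes every polynomial-time implementation of Group Lasso, MCP, SCAD, local search, or branch-and-bound with early termination. It allows any data-dependent linear preconditioning and any averaging of the fitted coefficient vectors. None of these methods can inherit the assumption-free guarantee of Proposition~\ref{prop:upper}.
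\end{remark}

\begin{remark}\label{rem:sharp}
Split the predictors arbitrarily into $q=\lceil p^{1/k}\rceil$ groups of size at most $\lceil p^{1-1/k}\rceil$. A $k$-sparse vector occupies at most $k$ groups, and Problem~\eqref{eq:l0} reduces to at most $2^kp$ least squares problems. By Proposition~\ref{prop:upper}, $O(kp^{1-1/k}\log p)$ observations then suffice. The same exponent is known for learning sparse parities~\cite{KS,BGM}, and the grouping device comes from~\cite{BGM}. Thus $k$ must grow as $\varepsilon\to0$ in Theorem~\ref{thm:main}. Conversely, the theorem shows that the saving in the exponent must vanish as $k$ grows, for every fixed polynomial time budget.
\end{remark}

\begin{remark}
The hard distributions have $\|\B\beta^*\|_1\le k(p+2)p^{D+3c+6}$. Their coefficients are polynomially large, and they can be written with $O(\log p)$ bits each. Some growth is necessary: with bounded covariates and bounded $\|\B\beta^*\|_1$, the slow rate for $\ell_1$-constrained least squares gives a constant $R^2$ from $O(\log p)$ observations.
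\end{remark}

\section{Concluding Remarks}\label{sec:conclusion}

When the covariate distribution is unrestricted, the discrete optimization in~\eqref{eq:l0} is responsible for almost the entire statistical benefit of sparsity in fitting a linear model. Allowing the fitted vector to be dense does not recover that benefit.

The restriction on the predictors plays a real part in our proof. A predictor that uses more than about $p/n$ linear forms may be able to locate the perturbed covariates and correct them, and Theorem~\ref{thm:main} says nothing about such a predictor. There are known obstacles to basing the hardness of learning with unrestricted predictors on worst-case assumptions such as NP-hardness~\cite{ABX}. The proof also depends on a non-Gaussian design and on evaluation at new observations. We have not determined whether a near-linear barrier holds for Gaussian designs or for in-sample prediction. Finally, our $k$ is exponential in $1/\varepsilon$, up to a logarithmic factor in the exponent, whereas Remark~\ref{rem:sharp} only forces $k\ge1/\varepsilon$.

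\appendix
\section{Proofs}

\subsection{Proof of Proposition~\ref{prop:gap}}

Call a binary matrix an \emph{$(s,d)$-expander} if every column contains exactly $d$ ones, and any $i\le s$ columns together have ones in at least $7di/8$ rows. We use two lemmas, proved in Sections~\ref{sec:prf-exist} and~\ref{sec:prf-tail}. The first is standard. The second extends the $\ell_1$ isometry argument of~\cite{BGIKS} to allow deleted rows.

\begin{lem}\label{lem:exist}
Let $d\ge8$, $w\ge1$, $m=2^{16}sw$ and $N\le w^{d/8}$. Form a $dm\times N$ matrix from $d$ blocks of $m$ rows by placing, independently for each column and block, a single one in a uniformly chosen row. This matrix is an $(s,d)$-expander with probability at least $1-1/255$.
\end{lem}

\begin{lem}\label{lem:tail}
Let $\M H$ be an $(s,d)$-expander, let $U$ be a set of rows, and suppose that $\|\M z\|_0\le s$. Then there is a set $I$ of at most $4|U|/d$ columns such that
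\[
\|\M z_{I^c}\|_1\le(2/d)\,\|(\M H\M z)_{U^c}\|_1 .
\]
In particular, taking $U=\emptyset$ gives $\|\M H\M z\|_1\ge(d/2)\|\M z\|_1$.
\end{lem}

Set
\[
W=u^{5h},\qquad d_0=8h,\qquad d_1=8(\ell+3),\qquad D=5h\ell+1,\qquad k=D\,(2d_1d_0^h)^D.
\]
Then $s=W^\ell<u^D$ and $p=W^{\ell+4}$. The constant $u_0$ is chosen so that the finitely many inequalities below that are stated for large $u$ all hold.

\smallskip
\noindent\textbf{Step 1: The basic system.} Apply Lemma~\ref{lem:exist} with expansion parameter $u$, $w=u$, $d=d_0$ and $N=L\le u^h$. This gives a matrix $\M H_0$ with $Q=2^{16}d_0u^2$ rows and one column $\M h_v$ for each vertex $v$.

The unknowns are of two kinds. There is a tensor $\B\mu\in(\RR^Q)^{\otimes h}$. For each pair of positions $i<j$ in $[h]$, there is also an array $\B\nu_{ij}$. Its entries $\nu_{ij}(v,v',\M t)$ are indexed by ordered pairs $(v,v')$ of adjacent vertices and by tuples $\M t=(t_l)_{l\ne i,j}\in[Q]^{h-2}$.

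Let $\M w_{ij}(v,v',\M t)$ be the product tensor with factor $\M h_v$ in position $i$, factor $\M h_{v'}$ in position $j$, and factor $\M e_{t_l}$ in every other position $l$. The equations are
\begin{equation}\label{eq:base}
\B\mu=\B\mu_{ij}:=\sum_{v,v',\M t}\nu_{ij}(v,v',\M t)\,\M w_{ij}(v,v',\M t),\qquad 1\le i<j\le h .
\end{equation}
Collect the unknowns in $\M z\in\RR^{p_0}$ and write~\eqref{eq:base} as $\M A\M z=\M 0$, where $\M A$ has entries in $\{0,\pm1\}$. Let $\M a_0^\top\M z$ be $d_0^{-h}$ times the sum of the entries of $\B\mu$. The matrix $\M A$ has at most $h^2Q^h$ rows and $p_0\le Q^h+h^2L^2Q^{h-2}$ columns. Both numbers are $O(u^{4h})$ for fixed $h$, and hence at most $W$ for large $u$.

Suppose that $v_1,\dots,v_h$ form a clique. Take $\B\mu=\bigotimes_l\M h_{v_l}$ and $\nu_{ij}(v_i,v_j,\cdot)=\bigotimes_{l\ne i,j}\M h_{v_l}$, and set all other entries to zero. This gives a binary vector $\M z^\circ$ with
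\begin{equation}\label{eq:base-yes}
\M A\M z^\circ=\M 0,\qquad\M a_0^\top\M z^\circ=1,\qquad\|\M z^\circ\|_1=d_0^h+\tbinom h2d_0^{h-2}\le2d_0^h .
\end{equation}

Now suppose that there is no clique of size $h$, and that $\M H_0$ is a $(u,d_0)$-expander. We claim that
\begin{equation}\label{eq:base-no}
|\M a_0^\top\M z|\le W\|\M A\M z\|_1\quad\text{whenever }\|\M z\|_0\le u .
\end{equation}
Put $\rho=\|\M A\M z\|_1$, so that $\|\B\mu-\B\mu_{ij}\|_2\le\rho$ for all $i<j$. For each position $i$, choose a nonempty set $V_i$ of at most $u$ vertices that contains every vertex used in position $i$ by a nonzero entry of one of the arrays. Let $\M K_i$ be the submatrix of $\M H_0$ with columns in $V_i$. By Lemma~\ref{lem:tail},
\[
\|\M K_i\M b\|_2\ge Q^{-1/2}\|\M K_i\M b\|_1\ge Q^{-1/2}\|\M b\|_2\quad\text{for all }\M b .
\]
Thus the pseudoinverse $\M K_i^+$ is a left inverse of $\M K_i$, with spectral norm at most $Q^{1/2}$.

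Let $\B\Pi_i$ be the orthogonal projection that applies $\M K_i\M K_i^+$ in position $i$, and let $\B\Pi=\B\Pi_1\cdots\B\Pi_h$. Both $\B\Pi_i$ and $\B\Pi_j$ fix $\B\mu_{ij}$. It follows that $\|\B\mu-\B\Pi_i\B\mu\|_2\le\rho$ for every $i$, and by telescoping,
\[
\|\B\mu-\B\Pi\B\mu\|_2\le h\rho .
\]
Next, define $\B\gamma=(\bigotimes_l\M K_l^+)\B\mu$, so that
\[
\B\Pi\B\mu=\sum_{(v_1,\dots,v_h)\in V_1\times\dots\times V_h}\gamma(v_1,\dots,v_h)\ \M h_{v_1}\otimes\dots\otimes\M h_{v_h}.
\]
Each tuple in this sum has positions $i<j$ for which $v_i$ and $v_j$ are not adjacent; equal vertices count as nonadjacent. Since $\M K_i^+$ and $\M K_j^+$ are left inverses, the tensor $(\bigotimes_l\M K_l^+)\B\mu_{ij}$ vanishes at that tuple. Hence $|\gamma(v_1,\dots,v_h)|\le Q^{h/2}\rho$.

There are at most $u^h$ tuples, and the entries of each product tensor sum to $d_0^h$. The entries of $\B\mu-\B\Pi\B\mu$ have a sum of absolute value at most $Q^{h/2}h\rho$. Therefore
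\[
|\M a_0^\top\M z|\le Q^{h/2}(u^h+h)\rho\le W\rho
\]
for large $u$, which proves~\eqref{eq:base-no}.

\smallskip
\noindent\textbf{Step 2: Chaining copies of the basic system.} Let $R=2^{16}d_1W^{\ell+1}$, which is at most $W^{\ell+2}$ for large $u$. Apply Lemma~\ref{lem:exist} with expansion parameter $s=W^\ell$, $w=W$, $d=d_1$ and $N=Rp_0\le W^{\ell+3}$. This gives a matrix $\M H_1\in\{0,1\}^{R\times Rp_0}$.

The full system has $D$ layers $\M z_1,\dots,\M z_D\in\RR^{Rp_0}$. Layer $i$ consists of $R$ blocks $\M z_{i,t}\in\RR^{p_0}$. The equations are
\begin{equation}\label{eq:chain}
\M A\M z_{i,t}=\M 0\quad(i\in[D],\ t\in[R]),\qquad
\M a_0^\top\M z_{i,t}-(\M H_1\M z_{i-1})_t=0\quad(2\le i\le D,\ t\in[R]).
\end{equation}
There are at most $2DW^{\ell+3}\le p$ equations and at most $p$ unknowns when $u$ is large. After padding with zero rows and columns, write~\eqref{eq:chain} as $\M M\M z=\M 0$, and define $\M a$ by $\M a^\top\M z=\M a_0^\top\M z_{1,1}$. The bounds on the entries and on the running time follow directly from the construction.

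\smallskip
\noindent\textbf{Step 3: Proof of part 1.} Set $\M z^*_{1,1}=\M z^\circ$, and let the other blocks of the first layer and the padded coordinates be zero. For $i\ge2$, set $\M z^*_{i,t}=(\M H_1\M z^*_{i-1})_t\,\M z^\circ$. By~\eqref{eq:base-yes}, the vector $\M z^*$ solves~\eqref{eq:chain} and satisfies $\M a^\top\M z^*=1$. Its entries are nonnegative integers, and $\|\M z^*_i\|_1\le2d_1d_0^h\|\M z^*_{i-1}\|_1$. Hence $\|\M z^*\|_0\le\|\M z^*\|_1\le k$.

\smallskip
\noindent\textbf{Step 4: Proof of part 2.} With probability at least $1-2/255>0.99$, both $\M H_0$ and $\M H_1$ are expanders. We work on this event. Let $\|\M z\|_0\le s$, and now put $\rho=\|\M M\M z\|_1$.

We construct vectors $\widetilde{\M z}_i$ for $i=D,\dots,1$ such that, with $\rho_i=\|\M z_i-\widetilde{\M z}_i\|_1$,
\begin{equation}\label{eq:induct}
\|\widetilde{\M z}_i\|_0\le s/u^{D-i}\qquad\text{and}\qquad\rho+\rho_i\le(2W^2)^{D-i}\rho .
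\end{equation}
Start with $\widetilde{\M z}_D=\M z_D$. Given $\widetilde{\M z}_i$, let $U_i=\{t:\|\widetilde{\M z}_{i,t}\|_0>u\}$. Then $|U_i|\le s/u^{D-i+1}$. Inequality~\eqref{eq:base-no} applies to every block of $\widetilde{\M z}_i$ outside $U_i$. Since $\|\M a_0\|_\infty\le1$ and the columns of $\M A$ have $\ell_1$ norm at most $W$, we obtain
\begin{equation}\label{eq:light}
\sum_{t\notin U_i}|\M a_0^\top\M z_{i,t}|\le\rho_i+W\sum_{t\notin U_i}\|\M A\widetilde{\M z}_{i,t}\|_1\le\rho_i+W(\rho+W\rho_i)\le2W^2(\rho+\rho_i).
\end{equation}
If $i\ge2$, the residuals of the second set of equations in~\eqref{eq:chain} have $\ell_1$ norm at most $\rho$. Hence
\[
\|(\M H_1\M z_{i-1})_{U_i^c}\|_1\le3W^2(\rho+\rho_i).
\]
Apply Lemma~\ref{lem:tail} to $\M z_{i-1}$ and $U_i$, and let $\widetilde{\M z}_{i-1}$ be the restriction of $\M z_{i-1}$ to the resulting set $I$. Because $d_1\ge8$, we have $|I|\le|U_i|$ and $\rho_{i-1}\le W^2(\rho+\rho_i)$. This gives~\eqref{eq:induct} for $i-1$.

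Finally, $|U_1|\le s/u^D<1$, so $U_1$ is empty. Inequalities~\eqref{eq:induct} and~\eqref{eq:light} with $i=1$ yield $|\M a^\top\M z|\le(2W^2)^D\rho\le p^D\rho$.\qed

\subsection{Proof of Lemma~\ref{lem:exist}}\label{sec:prf-exist}

Fix $i\le s$ columns and reveal their $di$ ones in turn. Given the past, each one falls in an occupied row with probability at most $s/m$. The probability that more than $di/8$ of them do so is at most $2^{di}(s/m)^{di/8}$. By a union bound, the matrix fails to be an expander with probability at most
\[
\sum_{i\ge1}\big(N2^d(s/m)^{d/8}\big)^i=\sum_{i\ge1}\big(N2^{-d}w^{-d/8}\big)^i\le\sum_{i\ge1}2^{-8i}=\frac1{255}.
\]
\qed

\subsection{Proof of Lemma~\ref{lem:tail}}\label{sec:prf-tail}

Number the columns in $\Supp(\M z)$ so that $|z_1|\ge\dots\ge|z_b|$, where $b\le s$. Call a one in these columns \emph{new} if no earlier column has a one in the same row, and \emph{repeated} otherwise. Let $c_i$ be the number of new ones of column $i$ in rows outside $U$, minus the number of its repeated ones.

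The first $i$ columns contain at least $7di/8$ new ones and at most $di/8$ repeated ones. At most $|U|$ of the new ones lie in rows of $U$. Therefore
\[
F(i):=\sum_{l\le i}(c_l-d/2)\ge di/4-|U|,\qquad F(0)=0 .
\]
Let $j$ minimize $F$ over $\{0,\dots,b\}$, and take $I=[j]$. Since $F(j)\le0$, we have $j\le4|U|/d$. All partial sums of $c_l-d/2$ that start at $l=j+1$ are nonnegative, so summation by parts gives
\[
\sum_{i>j}c_i|z_i|\ge\frac d2\sum_{i>j}|z_i| .
\]
Consider a row outside $U$ whose new one lies in a column $i>j$. The corresponding entry of $\M H\M z$ has absolute value at least $|z_i|-\sum_l|z_l|$, where $l>i$ runs over the columns with a repeated one in that row. Summing over these rows gives $\|(\M H\M z)_{U^c}\|_1\ge\sum_{i>j}c_i|z_i|$, and the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:support}}

Among the subsets of $\cE$ that index a basis of $\mathrm{span}\{\M B\M e_j:j\in\cE\}$, choose a set $I$ whose columns span a parallelepiped of largest volume. If the span is zero, take $I=\emptyset$. In either case $|I|\le r$.

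By Cramer's rule, every column indexed by $\cE$ has coordinates in $[-1,1]$ with respect to this basis. Hence $\cE\cap J_{\M B}(I)=\emptyset$. Also, $J_{\M B}(\cE)\subseteq J_{\M B}(I)$, because $I\subseteq\cE$.

Thus, if $|J_{\M B}(\cE)|>s$, there is a set $I$ with $|I|\le r$ such that $|J_{\M B}(I)|>s$ and $\cE$ misses $J_{\M B}(I)$. For a fixed $I$, this has probability at most $(1-\eta)^s\le e^{-\eta s}$. There are at most $(p+1)^r$ choices of~$I$.\qed

\subsection{Proof of Lemma~\ref{lem:shift}}

We condition on $\cE=I$ throughout. Let $J=J_{\M B}(I)$, and choose $\B\lambda$ with $\|\B\lambda\|_\infty\le p^D$ such that $\M b=\M a-\M M^\top\B\lambda$ vanishes on $J$. Then $\|\M b\|_1\le2p^{D+2}$.

By~\eqref{eq:J}, for each $j\notin J$ there is a vector $\B\zeta^{(j)}\in[-1,1]^p$, supported on $I$, with $\M B\B\zeta^{(j)}=\M B\M e_j$. Define $\B\zeta=\sum_{j\notin J}b_j\B\zeta^{(j)}$ and $\M v=\M b-\B\zeta$. Then $\B\zeta$ is supported on $I$, and
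\[
\M a=\M v+\M M^\top\B\lambda+\B\zeta,\qquad\M B\M v=\M 0,\qquad\|\B\zeta\|_\infty\le2p^{D+2},\qquad\|\M v\|_\infty\le4p^{D+2}.
\]
Write $f(\M x)=\Phi(\M B\M x,\M x)$, and consider
\[
\M x'=\M x-\frac{\delta y\,\M v}{p+2}=\frac{\M M^\top(\B\omega+\delta y\B\lambda)+(\B\xi+\delta y\B\zeta)_I}{p+2},\qquad
\M x''=\frac{\M M^\top\B\omega+\B\xi_I}{p+2}.
\]
Since $\M B\M x'=\M B\M x$, the Lipschitz condition gives $|f(\M x)-f(\M x')|\le4\delta p^{D+2}$.

Translating the uniform distribution on $[-1,1]^{2p}$ by a vector changes it in total variation by at most half the $\ell_1$ norm of that vector. As $|f|\le1$, it follows that
\[
\big|\EE[f(\M x')\mid y]-\EE[f(\M x'')\mid y]\big|\le\delta\big(\|\B\lambda\|_1+\|\B\zeta\|_1\big)\le3\delta p^{D+3}.
\]
Finally, $\M x''$ is independent of $y$, so $\EE[yf(\M x'')]=0$. Adding the two errors proves the lemma.\qed

\subsection{Proof of Proposition~\ref{prop:upper}}

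The optimal value of~\eqref{eq:l0} is zero. Hence, for some choice of $k$ groups, $\widehat{\B\beta}$ is the minimum norm solution of $\M X\B\beta=\M y$ supported on those groups. This consistent system has at most $kT$ unknowns, so it is equivalent to a subsystem of at most $kT$ equations.

Each choice of $k$ groups and at most $kT$ observations defines at most one candidate vector in this way. There are at most $q^k(n+1)^{kT}$ choices. A candidate is independent of the remaining observations, of which there are at least $n/2$. If it satisfies $P(\M x^\top\B\beta\ne y)>t$, it fits all of them with probability at most $e^{-nt/2}$.

Take $t=2[kT\log(n+1)+k\log q+\log(1/\alpha)]/n$. A union bound shows that $P(\M x^\top\widehat{\B\beta}\ne y)\le t$ with probability at least $1-\alpha$. The squared error of the clipped predictor is at most $4$, and it vanishes when $\M x^\top\widehat{\B\beta}=y$.\qed

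\subsection{Proof of Theorem~\ref{thm:main}}

Fix $\varepsilon$ and $c$, and suppose that no $k$ has the stated property. Put $\ell=\lceil8/\varepsilon\rceil$. Given any $h\ge2$, take $k$, $D$ and $u_0$ from Proposition~\ref{prop:gap}. By supposition, there is a procedure as in the theorem such that, for all large $p$,
\begin{equation}\label{eq:good}
\EE\,R^2_{P,c}(\widehat{\mathcal B})\ge p^{-c}\quad\text{for every }P\in\mathcal P(p,k).
\end{equation}
We use this procedure to detect cliques of size $h$.

Given a graph on $L$ vertices, let $u$ be the smallest power of two that is at least $\max\{u_1,L^{1/h}\}$. Here $u_1\ge u_0$ is a constant, independent of the graph. We choose it so large that the resulting $p$ satisfies~\eqref{eq:good}, $p\ge7$, $nr\le p^{1-\varepsilon}$ and
\[
(p+1)\exp\big(-p^{\varepsilon/2}/(4k)\big)\le p^{-3c-2}.
\]
Construct $(\M M,\M a)$ and run Algorithm~1. Since $s\ge p^{1-\varepsilon/2}$ and $\eta>1/(4nk)$, we have $\eta s\ge rp^{\varepsilon/2}/(4k)$. Together with the choice of $\delta$, this gives
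\begin{equation}\label{eq:small}
(p+1)^re^{-\eta s}\le p^{-3c-2}\qquad\text{and}\qquad7\delta p^{D+3}\le p^{-3c-2}.
\end{equation}

\smallskip
\noindent\textbf{Running time.} We abandon any run of the procedure that exceeds its time bound. Observations from $P_0$ are generated to the requested accuracy from the leading bits of the uniform variables in~\eqref{eq:design}. Each linear program has size $O(p^{C_1})$, where $C_1$ depends only on $c$. For fixed $h$ we have $p=O(L^{5(\ell+4)})$. The total time is therefore $O(L^C)$, where $C$ depends on $\varepsilon$ and $c$ but not on $h$.

\smallskip
\noindent\textbf{Case i): the graph has no clique of size $h$.} With probability at least $0.99$, inequality~\eqref{eq:gap} holds. Every set of size at most $s$ is then masked, and the algorithm correctly reports that there is no clique.

\smallskip
\noindent\textbf{Case ii): the graph has a clique of size $h$.} Fix $(\M M,\M a)$, and let $S$ and $P_*$ be as in Section~\ref{sec:design}. For a matrix $\M B\in\RR^{r\times p}$, define
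\[
\pi(\M B)=\PP\big(|J_{\M B}(\cE)|\le s\text{ and }J_{\M B}(\cE)\text{ is not masked}\big),
\]
where $\cE$ has its unconditional distribution. Since $\PP(\cE\cap S=\emptyset)\ge1-k\eta\ge1/2$, Lemma~\ref{lem:support} and~\eqref{eq:small} give
\[
\PP\big(J_{\M B}(\cE)\text{ is not masked}\mid\cE\cap S=\emptyset\big)\le2\pi(\M B)+2p^{-3c-2}.
\]
For any $\Phi$ as in Lemma~\ref{lem:shift}, we bound the conditional expectation given $\cE$ by $1$ on this event, and apply that lemma on its complement. We obtain
\[
\EE_{P_*}\big[y\,\Phi(\M B\M x,\M x)\big]\le2\pi(\M B)+3p^{-3c-2}.
\]
Now let $\mathcal B$ be a list of at most $p^c$ matrices, and let $f\in\mathcal F_c(\mathcal B)$. The last inequality applies to each function $\Phi_i/p^c$ in Definition~\ref{def:family}. Since $y^2=1$, we have $R^2_{P_*}(f)\le2\EE_{P_*}[yf(\M x)]$. Therefore
\[
R^2_{P_*,c}(\mathcal B)\le4p^{2c}\max_{\M B\in\mathcal B}\pi(\M B)+6p^{-c-2}\le4p^{2c}\max_{\M B\in\mathcal B}\pi(\M B)+\tfrac12p^{-c}.
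\]
By~\eqref{eq:good}, when the procedure is run on a sample from $P_*$,
\[
\EE\max_{\M B\in\widehat{\mathcal B}}\pi(\M B)\ge p^{-3c}/8 .
\]
In Step~1 of the algorithm, with probability at least $1-nk\eta\ge1/2$, none of the $n$ observations has a perturbed coordinate in $S$. Conditional on that event, the observations are independent with law $P_*$. Each repetition therefore reports a clique with probability at least $p^{-3c}/16$. The probability that all $64p^{3c}$ repetitions fail is at most $e^{-4}$.

\smallskip
In both cases the error probability is below $1/3$. As $h$ was arbitrary and $C$ does not depend on $h$, this contradicts Assumption~\ref{as:clique}.\qed

\subsection{Proof of Corollary~\ref{cor:methods}}

We apply Theorem~\ref{thm:main} with a larger constant $c'$, depending only on $c$, that covers the polynomial cost of the following conversions. In each case, the fitted predictor or its clipped version belongs to $\mathcal F_{c'}(\widehat{\mathcal B})$.

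In part~1, each coefficient vector is a matrix with one row, and $\Phi_i$ is the clipped link function for the chosen vector and zero for the others. Part~3 is the same with a single matrix of $r$ rows.

In part~2, write $f_j(t)=f_j'(0)t+\psi_j(t)$. By the Cauchy--Schwarz inequality, $|\psi_j'|\le\|f_j''\|_{L_2[-1,1]}$ on $[-1,1]$. Take $\M B_1=(f_1'(0),\dots,f_p'(0))$ and
\[
\Phi_1(t,\M x)=\clip\Big(t+\sum_j\psi_j(\clip(x_j))\Big),
\]
which is $p^c$-Lipschitz in $\M x$.

In part~4, the predictor is a sum over $O(p^c)$ leaves. Each term is bounded by one and depends only on the at most $r$ linear forms along the path to its leaf.\qed

\end{document}
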